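\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bO}{\mathbf O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Constant mean curvature hypersurfaces of Delaunay type\\ in every closed Riemannian manifold}
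\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed Riemannian manifold of dimension at least three contains Delaunay type hypersurfaces of every sufficiently large constant mean curvature. They lie along closed geodesics, which may be degenerate, and they are embedded when these geodesics are simple. With $N$ necks the Delaunay parameter can be as small as $CN^{-2}$, and this order is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The history and the main result}

Let $(M^{n+1},g)$, $n\ge2$, be a smooth closed connected Riemannian manifold. Hypersurfaces of large constant mean curvature (CMC) in $M$ are usually found by placing a small copy of a Euclidean model at a suitable position. For the round sphere, Ye \cite{Ye} did this at a nondegenerate critical point of the scalar curvature. Pacard and Xu \cite{PX} then obtained CMC spheres for every metric by a variational reduction. For the cylinder, Mazzeo and Pacard \cite{MP2} constructed CMC tubes around a nondegenerate closed geodesic, for radii outside a sequence of gaps. Mahmoudi, Mazzeo and Pacard \cite{MMP} extended this to nondegenerate minimal submanifolds.

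The unduloids of Delaunay \cite{De,HY} connect these two models. With mean curvature $n$ they form a family $D_\tau$, where $0<\tau<\tau_*=(n-1)^{n-1}/n^n$. It tends to a chain of unit spheres as $\tau\to0$ and to a cylinder as $\tau\to\tau_*$. Pacard asked whether Delaunay type CMC hypersurfaces exist in any compact Riemannian manifold. The question is recorded by Bettiol and Piccione \cite{BP}, who treat a class of cohomogeneity one manifolds.

The closest earlier result is due to Ma \cite{Ma}. He takes a simple nondegenerate closed geodesic in a $3$-manifold and a fixed $\tau\in(0,\frac14)$. For a sequence of mean curvatures tending to infinity, he finds two embedded CMC surfaces modeled on $D_\tau$ along the geodesic. For very thin necks the scalar curvature plays a role, as Butscher and Mazzeo \cite{BM} found in axially symmetric manifolds. Butscher \cite{Bu} derived an equation for the limit curves in dimension three, and glued spheres along networks which solve it and satisfy a nondegeneracy condition.

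We treat all dimensions, all metrics and all large mean curvatures, with estimates that are uniform as the necks shrink. Nondegeneracy is replaced by a homological condition: we work near an \emph{essential} set of closed geodesics, that is, one detected by the Morse theory of the energy (Definition \ref{def:ess}). A nondegenerate closed geodesic is essential, and every metric has an essential set.

Here is a first form of the main theorem. The terms ``Delaunay type'', ``error'' and ``$\delta$-close'' are explained in Definition \ref{def:del}, and Theorem \ref{thm:rig} gives the estimates.

\begin{thm}\label{thm:main}
Let $K$ be an essential set of closed geodesics in $(M^{n+1},g)$, $n\ge2$, and let $\delta>0$. There is $C$ such that each prescription below is met by at least two distinct CMC hypersurfaces of Delaunay type, which have error at most $\delta$ and are $\delta$-close to geodesics of $K$.
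\begin{enumerate}
\item Given any $H\ge C$ and any $\bar\tau\in[0,\tau_*]$: the mean curvature is exactly $H$, and all Delaunay parameters lie within $\delta$ of $\bar\tau$.
\item Given any integer $N\ge C$ and any $\bar\tau\in[CN^{-2},\tau_*]$: there are $N$ necks, and all Delaunay parameters lie within $\delta\bar\tau$ of $\bar\tau$.
\end{enumerate}
The hypersurfaces bound immersed solid tubes. They are embedded if the geodesics of $K$ are simple.
\end{thm}

Taking $\bar\tau=\tau_*$ in the first item gives nearly cylindrical CMC hypersurfaces also for the mean curvatures in the gaps of \cite{MP2}. For Pacard's question we obtain the following.

\begin{cor}\label{cor:all}
Every closed Riemannian manifold of dimension at least three contains Delaunay type CMC hypersurfaces as in Theorem \ref{thm:main}, for every sufficiently large mean curvature. They can be taken embedded if $M$ is not simply connected, or if $g$ has a simple nondegenerate closed geodesic.
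\end{cor}

The last condition holds for generic metrics, by the bumpy metric theorem and \cite{Ra}.

\begin{cor}\label{cor:count}
If $\dim M=3$ and the geodesics of $K$ have length $\ell_0$, there are at least $(\frac12-\frac1\pi-o(1))\ell_0H$ such surfaces of mean curvature $H$, as $H\to\infty$.
\end{cor}

One might hope for the same result along every closed geodesic and for every $\bar\tau>0$. Both extensions are false.

\begin{thm}\label{thm:sharp}
\begin{enumerate}
\item Every $M^{n+1}$ carries a metric with an isolated simple closed geodesic $\Gamma$ with the following property. For each $\tau^->0$ there is $\delta>0$ such that no CMC hypersurface of Delaunay type, with size and error at most $\delta$ and parameters at least $\tau^-$, is $\delta$-close to $\Gamma$.
\item Let $\Gamma$ be a closed geodesic to which $\nabla\Scal$ is not everywhere tangent. Consider CMC hypersurfaces of Delaunay type with $N\to\infty$ necks and errors $\delta\to0$, which are $\delta$-close to $\Gamma$. Then their parameters satisfy $N^2\max_j\tau_j\to\infty$.
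\item If the geodesic in the second item is also simple and nondegenerate, there are embedded CMC hypersurfaces of Delaunay type converging to a smooth simple closed curve which is not a geodesic of $g$. It is a geodesic of $(c-\Scal)^2g$ for some constant $c$.
\end{enumerate}
\end{thm}

Two points remain open here. For an arbitrary metric on a simply connected manifold we do not prove embeddedness, since we do not know that a simple closed geodesic exists. Also, our constants are not uniform as $\bar\tau\to\tau_*$, so we do not describe the bifurcation from the tubes itself.

Several tools come from earlier work: gluing modulo a finite dimensional space \cite{Ka}, weighted spaces on unduloids \cite{MP1}, the flux \cite{KKS}, and the use of the energy to remove the last obstructions \cite{PX,Ma}. The main point of our proof is to take the position and the flux of each neck as unknowns, and to measure the flux against vector fields which are Killing to third order. The slowly varying part of the problem then becomes a discrete geodesic equation. No explicit expansion of the mean curvature is needed.

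Section \ref{sec:geo} describes the hypersurfaces and their flux. Section \ref{sec:jac} estimates the Jacobi operator mode by mode. In Section \ref{sec:ex} we solve the equation up to a number of obstructions independent of $N$, and remove these by Morse theory. Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}. The appendices contain the facts we need on thin necks and on the loop space.

\section{Geometry of Delaunay hypersurfaces}\label{sec:geo}

\subsection{The initial hypersurface and the perturbation}

\subsubsection{Delaunay hypersurfaces in Euclidean space}

Write $Y=(x,y)\in\R\times\R^n$, $y=r\theta$, $\be=(1,0)$ and $\omega=|S^{n-1}|$. Vectors split as $p=(p^0,p^\perp)$. Mean curvature is the sum of the principal curvatures. The unduloid $D_\tau=\{r=\phi(x)\}$ has mean curvature $n$ and first integral
\[
\phi^{n-1}(1+\phi'^2)^{-1/2}-\phi^n=\tau .
\]
We place a neck at $x=0$. Its radius $\rho<1-\frac1n$ satisfies $\tau=\rho^{n-1}(1-\rho)$. If $l$ is the arclength of the profile, the outer normal is
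\[
\nu=(-\psi_0,\psi_1\theta),\qquad \psi_0=dr/dl,\qquad \psi_1=r+\tau r^{1-n}.
\]

The period $T(\tau)$ is real analytic. It tends to $2$ as $\tau\to0$ and to $2\pi\sqrt{n-1}/n\ne2$ as $\tau\to\tau_*$. So $T'(\tau)\neq0$ outside a discrete subset of $(0,\tau_*)$, and we call such $\tau$ \emph{regular}. For $n=2$, $T$ is the perimeter of Delaunay's rolling ellipse, with semi-axes $\frac12$ and $\sqrt\tau$. Then every $\tau$ is regular and $T$ ranges over $(2,\pi)$.

Fix $\alpha\in(0,1)$. Using H\"older norms for the cylindrical metric $r^{-2}g_{D_\tau}$, put
\[
\|w\|=\|r^{-3/2}w\|_{C^{2,\alpha}},\qquad \|f\|'=\|r^{1/2}f\|_{C^{0,\alpha}} .
\]
Fix $\tau^+<\tau_*$. For $\bar\tau\in(0,\tau^+]$ write $D=D_{\bar\tau}$ and $\bar T=T(\bar\tau)$. Constants may depend on $\tau^+$, but never on $\bar\tau$ or on the number of necks. The next lemma is proved in Appendix \ref{app:A}.

\begin{lem}\label{lem:del}
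\begin{enumerate}
\item The pieces $D\cap\{\frac14\le x/\bar T\le\frac34\}$ form a compact family of smooth hypersurfaces once a spherical zone is added for $\bar\tau=0$. For $0\le x\le \bar T/2$ and $a>0$,
\begin{equation}\label{eq:neck}
\int_0^l r^{a-1}\,dl\le C_ar^a,\qquad x\ge c\,\psi_0\,(\rho+r^2).
\end{equation}
\item There is $\delta_0>0$ such that for $|\log(\tau/\bar\tau)|\le\delta_0$ there are $O(n)$-equivariant diffeomorphisms $\iota_\tau:D\to D_\tau$, preserving $\{x=0\}$, with $\iota_{\bar\tau}={\rm id}$ and $\iota_\tau(Y+\bar T\be)=\iota_\tau(Y)+T(\tau)\be$. On $\{|x|\le\frac34\bar T\}$, the map $\iota_\tau$ and all its derivatives, in the cylindrical metric and in $\log\tau$, are $O(r)$. All derivatives of $T$ in $\log \tau$ are bounded.
\end{enumerate}
\end{lem}

For $\tau$ near $\bar\tau$ and small $p\in\R^{n+1}$, let $\mathcal R_p$ be the rotation in the plane of $\be$ and $p$ which takes $\be$ to the direction of $\be+p$. Put
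\[
Y_p=\mathcal R_p\circ\iota_{\tau|\be+p|},\qquad \mathsf T(p)=T(\tau|\be+p|)\,\mathcal R_p\be .
\]
Thus $Y_p$ parametrizes an unduloid with period vector $\mathsf T(p)$. Let $\nu_p$ be its normal. At $\tau=\bar\tau$ we get the Jacobi field $J_p=\nu\cdot\partial_sY_{sp}|_{s=0}$, and
\begin{equation}\label{eq:Jp}
J_p=p^0\,\nu\cdot\tau\partial_\tau\iota_\tau+(x\psi_1+r\psi_0)\,p^\perp\!\cdot\theta,\qquad
\mathsf T'(0)p=(\bar\tau T'(\bar\tau)p^0,\bar Tp^\perp).
\end{equation}

\subsubsection{Loops near the closed geodesics}

Let $\Lambda M=H^1(\R/\Z,M)$ and $E(\gamma)=\frac12\int|\dot\gamma|^2$. The circle acts by rotating the parameter, and $E$ satisfies the Palais--Smale condition \cite{Kl}. We write $\ell=\ell(\gamma)$ for the length and $\bt$ for the unit tangent.

\begin{Def}\label{def:ess}
Let $0<a<b$ be regular values of $E$. A \emph{block} is a rotation invariant, relatively open set $\cB\subset E^{-1}[a,b]$ which is a union of gradient lines of $E$ in $E^{-1}[a,b]$ and contains every critical point in its closure. Its homology is $H(\cB)=H_*(\cB,\cB\cap E^{-1}(a))$.

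A compact rotation invariant set $K$ of closed geodesics of common length $\ell_0>0$ is \emph{essential} if every neighborhood of $K$ contains a block whose homology over some field has finite nonzero dimension.
\end{Def}

\begin{lem}\label{lem:ess}
The following sets are essential:
\begin{enumerate}
\item the orbit of an isolated closed geodesic with nonzero local homology, and any compact Morse--Bott manifold of closed geodesics of common length, in particular the orbit of a nondegenerate closed geodesic;
\item if $\pi_1(M)\ne0$, the set of shortest noncontractible closed geodesics, all of which are simple;
\item if $\pi_1(M)=0$, the set of all closed geodesics of length $\ell_0$, for a suitable $\ell_0$.
\end{enumerate}
\end{lem}

This is standard Morse theory; see Appendix \ref{app:B}. Since $K$ may be degenerate, we build hypersurfaces along a finite dimensional family of nearby loops.

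Embed $M$ isometrically in some $\R^d$. Let $\V$ be the space of $\R^d$-valued trigonometric polynomials of degree at most $m$, with the $L^2$ product, and let $\Pi$ be the orthogonal projection onto $\V$. Along an immersed loop $\gamma$, the symbol $\perp$ denotes pointwise projection to the normal space of $\gamma$ in $M$. Fix $m$ and $\mu>0$ so large that
\begin{equation}\label{eq:coer}
\int\big(|D_tu|^2-\langle R(u,\dot\gamma)\dot\gamma,u\rangle\big)+\mu|\Pi u|^2\ge c\|u\|_{H^1}^2
\end{equation}
for all $\gamma\in K$ and all normal fields $u$. This is possible because the integral is at least $\int(|\dot u|^2-C|u|^2)$, computed in $\R^d$. Consider the pairs $(\gamma,\lambda)\in\Lambda M\times\V$ with
\begin{equation}\label{eq:M}
D_t\dot\gamma+\lambda^\perp=0 .
\end{equation}
Such loops are smooth and have constant speed. For a variation $(u,\zeta)$ of $(\gamma,\lambda)$ put
\[
\Theta(u,\zeta)=\Big(\Pi u^\perp+\frac\zeta\mu,\ \int\langle u,\bt\rangle\Big)\in\V\times\R,
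\qquad\text{and let}\qquad \mathcal E(\gamma,\lambda)=E(\gamma)+\frac{|\lambda|^2}{2\mu}.
\]
At a solution of \eqref{eq:M} we have $d\mathcal E=(\lambda,0)\cdot\Theta$, for all variations.

\begin{lem}\label{lem:red}
Near $K\times\{0\}$ the solutions of \eqref{eq:M} form a finite dimensional manifold, and $\Theta$ is an isomorphism on its tangent spaces. Let $\cM$ be a small compact rotation invariant neighborhood of $K\times\{0\}$ in this manifold, with smooth boundary.

There is a neighborhood $U$ of $K$ in $\Lambda M$ with the following property. Each smooth, $C^3$-small function $h$ on $\cM$ determines smooth maps $E_h:U\to\R$ and $\lambda_h:U\to\V$ with $\|E_h-E\|_{C^2}\le C\|h\|_{C^3}$. If $\gamma$ is critical for $E_h$, then $(\gamma,\lambda_h(\gamma))$ is a critical point of $\mathcal E+h$ on $\cM$, with the same critical value. The construction commutes with rotations.
\end{lem}

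\begin{proof}
Add a term $\vartheta\bt$, $\vartheta\in\R$, to \eqref{eq:M}. Periodicity of the speed forces $\vartheta=0$, so the solutions do not change. At $K\times\{0\}$, the linearization restricted to $\ker\Theta\times\R$ has components
\[
\ddot u^0+\vartheta,\qquad D_t^2u^\perp+R(u^\perp,\dot\gamma)\dot\gamma-\mu(\Pi u^\perp)^\perp ,
\]
where $u^0=\langle u,\bt\rangle$ has mean zero. By \eqref{eq:coer} it is an isomorphism from $C^2$ to $C^0$. Since $\Theta$ is onto, the implicit function theorem gives the first assertion.

Use $\ker\Theta$ as a normal bundle of $\cM$ in $\Lambda M\times\V$. The pointwise exponential map gives an equivariant tubular neighborhood with projection $\pi$. The restriction of $\mathcal E$ to each fiber is critical on $\cM$, and by \eqref{eq:coer} it is strictly convex near $K\times\{0\}$. So near $K\times\{0\}$ the critical points of $\mathcal E+h\circ\pi$ are those of $\mathcal E+h$ on $\cM$. Solve $\lambda=-\mu\,\partial_\lambda(h\circ\pi)(\gamma,\lambda)$ for $\lambda=\lambda_h(\gamma)$ by contraction, and put $E_h(\gamma)=(\mathcal E+h\circ\pi)(\gamma,\lambda_h(\gamma))$.
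\end{proof}

\subsubsection{Delaunay type hypersurfaces and the precise theorem}

\begin{Def}\label{def:del}
A closed immersed hypersurface $\Sigma$ is of \emph{Delaunay type}, with \emph{size} $\ep$, $N$ \emph{necks} and \emph{error} at most $\delta$, if there are points $q_j$, unit vectors $e_j\in T_{q_j}M$ and \emph{parameters} $\tau_j\in(0,\tau_*)$, $j\in\Z/N$, such that:
\begin{enumerate}
\item $|\ep^{-1}\exp_{q_j}^{-1}q_{j+1}-T(\tau_j)e_j|+|e_{j+1}-e_j|+|\tau_{j+1}/\tau_j-1|\le\delta$, where vectors are compared by parallel transport;
\item $\Sigma$ is a cyclic union of $N$ pieces, consecutive pieces overlapping at their ends. Identify $T_{q_j}M$ with $\R^{n+1}$ so that $e_j=\be$. Then the $j$th piece is the image under $Y\mapsto\exp_{q_j}(\ep Y)$ of the normal graph over $D_{\tau_j}\cap\{|x|\le\frac23T(\tau_j)\}$ of a function $w_j$ with $\|w_j\|\le\delta$.
\end{enumerate}
When we call $\Sigma$ CMC, we mean that its mean curvature is $n/\ep$. It is \emph{$\delta$-close} to a constant speed loop $\gamma$ if, for all $j$,
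\[
\dist\big((q_j,e_j),(\gamma,\bt)(j/N)\big)+|N\ep T(\tau_j)-\ell(\gamma)|\le\delta .
\]
Two hypersurfaces are \emph{distinct} if they do not differ by a reparametrization.
\end{Def}

Throughout we put
\[
\eta=\frac1N+\frac1{N^2\bar\tau}.
\]

\begin{thm}\label{thm:rig}
Let $K$ be an essential set of closed geodesics of length $\ell_0$, and let $\tau^+<\tau_*$.

{\rm(A)} There is $C_0$ such that for every $C^2$-neighborhood $\mathcal U$ of $K$ the following holds for $\bar\tau\in(0,\tau^+]$ and $N\in\mathbb N$, whenever $\eta$ is small enough. There are two distinct CMC hypersurfaces of Delaunay type with $N$ necks and error at most $C_0\min\{N^{-1},(N^2\bar\tau)^{-1}\}$. For each of them there are a constant speed loop $\gamma\in\mathcal U$ and a number $\tau$ such that the hypersurface is $C_0(N^2\bar\tau)^{-1}$-close to $\gamma$, and
\begin{equation}\label{eq:final}
|D_t\dot\gamma|+|\tau_j/\tau-1|\le\frac{C_0}{N^2\bar\tau},\qquad |\tau/\bar\tau-1|\le C_0\eta .
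\end{equation}

{\rm(B)} If $\bar\tau$ lies in a compact set $J$ of regular parameters, we may instead prescribe the size to be exactly $\ep=\ell_0/(NT(\bar\tau))$. The constants then depend on $J$, and the last inequality in \eqref{eq:final} is replaced by $|\tau-\bar\tau|\le C_0(N^{-2}+|\ell(\gamma)-\ell_0|)$.

In both cases the hypersurfaces bound immersed solid tubes, and they are embedded if the geodesics of $K$ are simple.
\end{thm}

\begin{rmk}
If $K$ is the orbit of a nondegenerate geodesic, then in (B) the bound on $D_t\dot\gamma$ puts $\gamma$ within $O(\ep^2)$ of $K$. For $n=2$ and $J$ a point, this gives the two surfaces of \cite{Ma}, with the same sizes and the same distance $O(\ep^2)$ from the model. Compactness of $M$ is no restriction in that case, since we may change $M$ away from the geodesic.
\end{rmk}

\subsubsection{The perturbation}

Fix $N$ and $\bar\tau$ with $\eta$ small. The \emph{parameters} of the construction are $(\gamma,\lambda)\in\cM$ and a number $\tau$ with $|\log(\tau/\bar\tau)|$ small. Let $F(t):\R^{n+1}\to T_{\gamma(t)}M$ be an orthonormal frame with $F\be=\bt$, whose other vectors are parallel for the normal connection. Then $F(t+1)=F(t)\mathsf R$ with $\mathsf R\in O(n)$. We write vectors along $\gamma$ in this frame and put $t_j=j/N$.

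The \emph{unknown} is $\xi=(w,u,p,c,\zeta,\vartheta,\sigma)$. Here:
\begin{itemize}
\item $u,p,c$ are sequences in $\R^{n+1}$ with $u_{j+N}=\mathsf R^{-1}u_j$, and likewise for $p,c$;
\item $\zeta\in\V$ and $\vartheta,\sigma\in\R$;
\item $w$ is a function on $D$ with $w(Y+N\bar T\be)=w(\mathsf RY)$, such that
\begin{equation}\label{eq:gauge}
w\text{ and }\partial_xw\text{ are orthogonal to }1,\theta_1,\dots,\theta_n\text{ on every neck }\{x=j\bar T\}.
\end{equation}
\end{itemize}
With $u_j'=N(u_{j+1}-u_j)$, the norm is
\[
\|\xi\|=\|w\|+\sup_j\big(|u_j|+|u'_j|+|p_j|+|c_j|\big)+|\zeta|+|\vartheta|+|\sigma| .
\]
We work in a ball of small fixed radius. The entries $c,\zeta,\vartheta$ are multipliers, and the others determine a hypersurface as follows. Put
\[
\ep=\frac{\ell\,e^{-\sigma}}{NT(\tau)},\qquad q_j=\exp_{\gamma(t_j)}(F(t_j)u_j),\qquad \Phi_j(Y)=\exp_{q_j}(\ep F_jY),
\]
where $F_j$ is the parallel transport of $F(t_j)$ to $q_j$. Let $\chi$ be a fixed smooth nondecreasing function of $x/\bar T$, equal to $0$ up to $\frac25$ and to $1$ from $\frac35$ on. Let $\beta=\partial_x\chi$. The \emph{$j$th cell} $\Sigma_j$ is the image under $\Phi_j$ of
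\begin{equation}\label{eq:cell}
(1-\chi)\big(Y_{p_j}+w\nu_{p_j}\big)(Y)+\chi\,\Phi_j^{-1}\Phi_{j+1}\Big(\big(Y_{p_{j+1}}+w\nu_{p_{j+1}}\big)(Y-\bar T\be)\Big),
\end{equation}
where $Y\in D\cap\{0\le x\le\bar T\}$ and $w$ is evaluated at $Y+j\bar T\be$ in both terms. The cells form a closed immersed hypersurface $\Sigma$, which does not depend on the choice of $F(0)$. Its neck data are $q_j$, $e_j=F_j\mathcal R_{p_j}\be$ and $\tau_j=\tau|\be+p_j|$.

We call a quantity \emph{tame} if it is bounded independently of $N,\bar\tau,j$, together with its derivatives of each order in $(\gamma,\lambda)$, $\log\tau$ and $\xi$. We write $\bO(a)$ for $a$ times a tame quantity, while $O(a)$ is only a bound.

The spaces depend on $\gamma$ through $\mathsf R$. To differentiate near a loop with holonomy $\mathsf R_0$, choose $G(t)\in O(n)$, smooth in $(t,\gamma,\lambda)$, with $G(t+1)=\mathsf R_0^{-1}G(t)\mathsf R$. Multiply sequences by $G(t_j)$, and transport functions by $(x,y)\mapsto(x,G(x/N\bar T)y)$. This preserves \eqref{eq:gauge} and only composes \eqref{eq:cell} with a tame reparametrization. We do this without further mention.

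\subsection{The mean curvature and the flux}

\subsubsection{The relative position of two necks}

Let $v_j=\Phi_j^{-1}(q_{j+1})$. Let $O_j$ be the matrix, in the frames $F_{j+1}$ and $F_j$, of parallel transport from $q_{j+1}$ to $q_j$. The usual expansions in normal coordinates give, smoothly on bounded sets,
\begin{equation}\label{eq:normal}
\begin{gathered}
g_j:=\ep^{-2}\Phi_j^*g=g_{\rm euc}-\tfrac13\ep^2\langle R(\cdot,Y)Y,\cdot\rangle+\bO(\ep^3),\\
\Phi_j^{-1}\Phi_{j+1}(Y)=v_j+O_jY+\bO(\ep^2).
\end{gathered}
\end{equation}
Moreover $g_j-g_{\rm euc}$ vanishes to second order at $Y=0$.

\begin{lem}\label{lem:pos}
The quantities $N\ep v_j$ and $N(O_j-I)$ are tame. At $u=0$ they equal $\ell\be$ and $F^{-1}D_tF(t_j)$, up to errors which are $\bO(N^{-1})$ and $O(|\lambda|/N)$. At $u=0$, $\lambda=0$, their derivatives in the direction $u$ are $u_j'$ and $R(u_j,\dot\gamma)$, up to $O((|u_j|+|u_j'|)/N)$.
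\end{lem}

\begin{proof}
Both $\ep v_j$ and $O_j-I$ are smooth functions of $1/N$, $t_j$, $u_j$, $u_j'$, $\lambda$ and the initial data of $(\gamma,F)$ at $t_j$. They vanish at $1/N=0$, so their products with $N$ are smooth too. At $1/N=0$ these products are the velocity of the curve $\exp_\gamma(Fu)$ and the covariant derivative of the transported frame along it. For $u=0$, $\lambda=0$ they equal $\ell\be$ and $0$ for every $N$. The derivatives in $u$ follow from $D_s\partial_t=D_t\partial_s$ and $[D_s,D_t]=R(\partial_s,\partial_t)$, applied to $\exp_\gamma(sFu)$.
\end{proof}

Note that $F^{-1}D_tF=O(|\lambda|)$ and $(F^{-1}D_tF)\be=-\lambda^\perp/\ell$.

\subsubsection{The mean curvature}

From now on $H$, normals and integrals on $\Sigma$ refer to the metric $\ep^{-2}g$, unless we say otherwise. So the equation to solve is $H=n$. Define the \emph{defects} and the corresponding Jacobi field by
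\[
a_j=v_j-\mathsf T(p_j),\qquad b_j=p_{j+1}-p_j,\qquad \mathcal J(a,b)=\nu\cdot a+J_b(\,\cdot-\bar T\be).
\]
Let $L=\Delta+|{\rm II}|^2$ be the Jacobi operator of $D$.

\begin{lem}\label{lem:H}
On the $j$th cell, in the norm $\|\cdot\|'$,
\[
H-n=\mathcal H(\tau,p_j;a_j,b_j,w)+\bO(1)\cdot(O_j-I)+\bO(\ep^2).
\]
Here $\mathcal H$ has uniformly bounded derivatives of each order in $(\log\tau,p,a,b,w)$, and $\mathcal H(\tau,p;0,0,0)=0$. Its derivative in $(a,b,w)$ at $(\bar\tau,0;0,0,0)$ is $-L(w+\chi\mathcal J(a,b))$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the Euclidean value of $H-n$, obtained by putting $\ep=0$ and $O_j=I$ in \eqref{eq:normal}. For $a=b=0$ and $w=0$, the cell is part of an exact unduloid. The normal velocity of \eqref{eq:cell} is $w+\chi\mathcal J(a,b)$, which gives the derivative.

On $\{\frac14\le x/\bar T\le\frac34\}$ the bounds follow from Lemma \ref{lem:del} and \eqref{eq:normal}. Elsewhere, use the chart of the nearest neck and dilate by $1/r$ about the given point. By Lemma \ref{lem:del}, $r(H-n)$ is then a function, with uniformly bounded derivatives, of the position, of $\log\tau$ and $p$, of the cylindrical $2$-jet of $w/r$, and of the $1$-jet of the dilated metric. It vanishes when $w=0$ and the metric is Euclidean. The jet of $w/r$ is $O(r^{1/2}\|w\|)$, and the dilated metric is Euclidean up to $\bO(\ep^2r^2)$. So we may divide by $r^{1/2}$ and keep all bounds.
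\end{proof}

\subsubsection{The flux}

In the chart $\Phi_j$, the $j$th neck sphere lies in the hyperplane through $0$ orthogonal to $\be+p_j$, and bounds a disc $\Delta_j$ there. The cell $\Sigma_j$ and the discs $\Delta_j,\Delta_{j+1}$ bound a region $\Omega_j$. For a vector field $Z$ let
\[
\Fl_j(Z)=\int_{\partial\Delta_j}\langle Z,\text{conormal of }\Sigma\rangle-n\int_{\Delta_j}\langle Z,\text{normal of }\Delta_j\rangle ,
\]
with both unit vectors pointing forward. The divergence theorem gives
\begin{equation}\label{eq:div}
\int_{\Sigma_j}(H-n)\langle Z,\nu_\Sigma\rangle=\Fl_j(Z)-\Fl_{j+1}(Z)+\int_{\Sigma_j}\dv_\Sigma Z-n\int_{\Omega_j}\dv Z .
\end{equation}
The neck sphere has area comparable to $\tau$, so $\Fl_j(Z)=\bO(\tau)$ for tame smooth $Z$. Integrals of tame smooth integrands over $\Sigma_j$ are tame. By Stokes' theorem so are those over $\Omega_j$. For the exact unduloid $D_\tau$ and a Euclidean Killing field $Z$, the flux is $\omega\tau\,\be\cdot Z(0)$.

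We now choose the test fields. Given $a\in\R^{n+1}$, move $F_j$ by parallel transport along the geodesic $s\mapsto\Phi_j(sa)$. This moves the whole chart $\Phi_j$. Let $Z_{j,a}$ be its velocity field at $s=0$. In the chart, $Z_{j,a}=a+\bO(\ep^2)$. The frame moves with $g$-speed $\ep|a|$, so differentiating \eqref{eq:normal} gives
\begin{equation}\label{eq:kill}
\mathcal L_{Z_{j,a}}g_j=\ep^3\mathsf h_a,\qquad \mathsf h_a=-\tfrac13\langle(\nabla_aR)(\cdot,Y)Y,\cdot\rangle+\bO(\ep).
\end{equation}
Define the flux $P_j$ and the force $m_j$ by
\[
P_j\cdot a=\Fl_j(Z_{j,a}),\qquad m_j\cdot a=\int_{\Sigma_j}(H-n)\langle Z_{j,a},\nu_\Sigma\rangle .
\]

\begin{lem}\label{lem:flux}
We have
\begin{align}
P_j&=\omega\tau\big(\be+p_j+Q_j+\bO(\ep^2)\big),\label{eq:P}\\
m_j&=P_j-O_jP_{j+1}+\tau\ep^2A_j+\ep^3B_j .\label{eq:m}
\end{align}
Here $Q_j,A_j,B_j$ are tame, $Q_j$ vanishes to second order at $w=0$, and $A_j=\bO(N^{-1})$ at $\xi=0$. Moreover
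\begin{equation}\label{eq:B}
B_j\cdot a=\frac12\int_{\Sigma_j}\tr_\Sigma \mathsf h_a-\frac n2\int_{\Omega_j}\tr \mathsf h_a .
\end{equation}
\end{lem}

\begin{proof}
Up to $\bO(\tau\ep^2)$, $P_j$ is the Euclidean flux, which equals $\omega\tau(\be+p_j)$ at $w=0$. After undoing $\mathcal R_{p_j}$, its derivative in $w$ is an $O(n)$-equivariant linear map from the Cauchy data of $w$ on the neck to $\R\oplus\R^n$. Such a map sees only spherical harmonics of degrees $0$ and $1$. So it vanishes by \eqref{eq:gauge}, and \eqref{eq:P} follows.

In the chart $\Phi_{j+1}$ write $Z_{j,a}-Z_{j+1,O_j^{-1}a}=\ep^2\Xi$, where $\Xi$ is smooth in all the data, down to $\ep=0$. Then \eqref{eq:div} and \eqref{eq:kill} give \eqref{eq:m} and \eqref{eq:B}, with $A_j\cdot a=-\Fl_{j+1}(\Xi)/\tau$.

By \eqref{eq:kill}, $\Xi$ is a Euclidean Killing field up to $\bO(\ep)$. Along the geodesic from $q_j$ to $q_{j+1}$, the field $Z_{j,a}$ is a Jacobi field with zero initial derivative. Its tangential component is therefore constant, and so $\Xi(0)\perp O_j^{-1}v_j$. At $\xi=0$ we have $O_j^{-1}v_j=T(\tau)\be+\bO(N^{-1})$. Hence $\Fl_{j+1}(\Xi)=\omega\tau\,\be\cdot\Xi(0)+\bO(\tau\ep)=\bO(\tau/N)$.
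\end{proof}

\section{Jacobi operator}\label{sec:jac}

\subsection{Basic properties}

In this section $\tau=\bar\tau$ and $\varsigma=\tau r^{1-n}$. On $D$ we have
\[
|{\rm II}|^2=n+n(n-1)\frac{\varsigma^2}{r^2},\qquad \Delta r=\frac{n-1}r-n\psi_1,\qquad \psi_1=r+\varsigma,\qquad \varsigma\le\frac\rho r .
\]
The operator $L$ preserves spherical harmonics in $\theta$ of degree $0$, of degree $1$, and of degree at least $2$. As in \cite{Ma} we call these the 0th mode, the 1st mode and the high mode. Translations give $L\psi_0=0$ and $L(\psi_1\theta_i)=0$. Our aim is the following estimate, which is uniform in $N$ and $\bar\tau$.

\begin{prop}\label{prop:lin}
Let $w$ and the sequences $a,b,c$ be periodic up to $\mathsf R$ as above, and let $w$ satisfy \eqref{eq:gauge}. Suppose that on the $j$th cell, for every $j$,
\[
L\big(w+\chi\mathcal J(a_j,b_j)\big)+\beta\,\nu\cdot c_j=f .
\]
Then $\|w\|+\sup_j(|a_j|+|c_j|)\le C(\|f\|'+\sup_j|b_j|)$.
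\end{prop}

The terms $L(\chi\mathcal J)$ and $\beta\,\nu\cdot c_j$ have no high mode, and they vanish outside $\{\frac25\le x/\bar T\le\frac35\}$.

\subsection{High mode}

The eigenvalues of $-\Delta_{S^{n-1}}$ on the high mode are at least $2n$. Let $L_2=L-2n/r^2$, acting on functions of $x$. Since $|\nabla r|\le1$ and $\psi_1\ge r$,
\begin{align*}
r^{1/2}L_2(r^{3/2})&\le\tfrac32(n-\tfrac12)-2n+n(n-1)\varsigma^2\le-\tfrac74+n^2\varsigma^2,\\
r^{1/2}L_2(\rho^{3/2}\psi_1)&=-(n+1)(\rho/r)^{3/2}\psi_1\le-\varsigma^{5/2}.
\end{align*}
Choose $C_n$ with $n^2\varsigma^2\le\frac34+C_n\varsigma^{5/2}$ for all $\varsigma\ge0$. Then $\mathsf B=r^{3/2}+C_n\rho^{3/2}\psi_1$ is comparable to $r^{3/2}$ and satisfies $L_2\mathsf B\le-r^{-1/2}$.

Let $\mathsf w(x)$ be the $L^2(S^{n-1})$ norm of the high mode of $w$. It is periodic, and $L_2\mathsf w\ge-C\|f\|'r^{-1/2}$ where $\mathsf w>0$. If $\mathsf w/\mathsf B$ has maximum $k>0$, then at the maximum point $L_2\mathsf w\le kL_2\mathsf B\le-kr^{-1/2}$. Hence
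\begin{equation}\label{eq:high}
\mathsf w\le C\|f\|'r^{3/2}.
\end{equation}

\subsection{1st mode}

Let $w^\flat$ be the sum of the 0th and 1st modes of $w$. By \eqref{eq:gauge} it solves ordinary differential equations with zero Cauchy data at each neck. We claim that
\begin{equation}\label{eq:low}
|w^\flat|+r|\nabla w^\flat|\le C\|f\|'r^{3/2}\qquad\text{for }|x-j\bar T|\le\tfrac25\bar T .
\end{equation}
It suffices to treat $0\le x\le\frac25\bar T$ and to bound $w^\flat$ itself, since the equation then bounds the derivative.

Write a component of the 1st mode as $\psi_1z(l)\theta_i$, and let $f_i(l)\theta_i$ be the same component of $f$. Then
\begin{equation}\label{eq:ode}
(r^{n-1}\psi_1^2z')'=r^{n-1}\psi_1f_i,\qquad z(0)=z'(0)=0 .
\end{equation}
Both $r^{n-1}\psi_1=r^n+\tau$ and $r/\psi_1$ increase with $l$. Two applications of \eqref{eq:neck} with $a=\frac12$ give $|z'|\le C\|f\|'r^{1/2}/\psi_1$ and then $|z|\le C\|f\|'r^{3/2}/\psi_1$. This is \eqref{eq:low} for the 1st mode.

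\subsection{0th mode}

The operator $r^2L$ has uniformly bounded coefficients in the cylindrical metric. So Gronwall's inequality carries \eqref{eq:low} across any interval of bounded cylindrical length. This leaves only the case $\rho\le\frac1{100}$ and the region $2\rho\le r\le\frac12$, where $\psi_0\ge\frac12$.

There we write the 0th mode as $\psi_0z$. It satisfies the differential equation in \eqref{eq:ode} with $\psi_0$ in place of $\psi_1$, and $|z|+r|z'|\le C\|f\|'\rho^{3/2}$ at $r=2\rho$. By \eqref{eq:neck} we get $r^{n-1}|z'|\le C\|f\|'r^{n-1/2}$ and then $|z|\le C\|f\|'r^{3/2}$. This proves \eqref{eq:low}.

\subsection{Matching between two necks}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Normalize so that $\|f\|'+\sup|b_j|\le1$. Multiply the equation by $\nu$, integrate over the $j$th cell, and use Green's formula. The function $w$ contributes nothing, by \eqref{eq:gauge}. Neither does $\chi\,\nu\cdot a_j$, because the Wronskian of two translation fields over a neck is zero. Thus $(\int\beta\,\nu\otimes\nu)c_j=O(1)$. This matrix is uniformly positive by Lemma \ref{lem:del}, so $|c_j|\le C$.

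By \eqref{eq:low}, the function $w^\flat+\chi\mathcal J(a_j,b_j)$ has bounded Cauchy data at $x=\frac25\bar T$. By the equation it is bounded up to $x=\frac34\bar T$. On $\{\frac35\le x/\bar T\le\frac34\}$ we have $\chi=1$, and $w^\flat$ is bounded by \eqref{eq:low} for the next neck. So $\nu\cdot a_j$ is bounded on this zone, which gives $|a_j|\le C$. Now $|w^\flat|\le Cr^{3/2}$ everywhere. Together with \eqref{eq:high} and the Schauder estimates for $r^2L$, this gives $\|w\|\le C$.
\end{proof}

\section{The existence of CMC hypersurfaces}\label{sec:ex}

\subsection{A fixed point argument}

Put $\hat\lambda=\lambda+\zeta$. We solve $\cG=(\cG_1,\cG_2,\cG_3)=0$, where
\begin{align*}
\cG_1&=H-n-\beta\,\nu\cdot c_j\qquad\text{on the $j$th cell},\\
(\cG_2)_j&=\frac{m_j}{\omega\tau}-\frac1{N\ell}\big(\hat\lambda^\perp(t_j)+\vartheta\be\big),\\
\cG_3&=\Big(\Pi_Nu+\frac\zeta\mu,\ \frac1N\sum_{j=1}^Nu_j^0,\ \frac1N\sum_{j=1}^Np_j^0\Big).
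\end{align*}
Here $\Pi_Nu\in\V$ is defined by $\Pi_Nu\cdot\lambda'=\frac1N\sum_ju_j\cdot\lambda'^\perp(t_j)$ for all $\lambda'\in\V$. We measure $\cG_1$ by $\|\cdot\|'$, and $\cG_2$ by the discrete $W^{-1,\infty}$ norm
\[
\|k\|_*=\inf\big\{\sup|k^1_j|+\sup|k^2_j|\ :\ k_j=k^1_{j+1}-k^1_j+k^2_j/N\big\},
\]
all sequences being periodic up to $\mathsf R$.

\begin{prop}\label{prop:fix}
After shrinking $\cM$, there is $\delta_1>0$ such that the following holds when $\eta$ is small. For $(\gamma,\lambda)\in\cM$ and $|\log(\tau/\bar\tau)|\le\delta_1$, the equation $\cG=0$ has a unique solution in a ball of fixed radius. As a function of the parameters it satisfies
\begin{equation}\label{eq:xi}
\xi=\bO(\eta),\qquad \|\xi\|\le C\Big(\frac{|\lambda|}N+\frac1{N^2\bar\tau}\Big).
\end{equation}
Rotating $(\gamma,\lambda)$ by $1/N$ gives the same hypersurface, with the necks relabeled by a shift.
\end{prop}

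\begin{proof}
\textbf{Step 1. The error.} By \eqref{eq:m},
\[
\frac{m_j}{\omega\tau}=\frac{P_j-P_{j+1}}{\omega\tau}-(O_j-I)\frac{P_{j+1}}{\omega\tau}+\frac{\ep^2}\omega A_j+\frac{\ep^3}{\omega\tau}B_j .
\]
The last two terms are $N^{-1}\bO(\eta)$. So $\cG$ is tame in our norms, by Lemmas \ref{lem:pos}--\ref{lem:flux}.

At $\xi=0$ we have $b_j=0$, $P_j/\omega\tau=\be+\bO(N^{-2})$ and $A_j=\bO(N^{-1})$. By Lemma \ref{lem:pos}, each of $a_j$, $O_j-I$ and $N(O_j-I)\be+\lambda^\perp/\ell$ is $\bO(N^{-1})$ and $O(|\lambda|/N)$. Hence $\cG(0)$ satisfies both bounds in \eqref{eq:xi}.

\textbf{Step 2. The linearization.} We claim that $D_\xi\cG(0)$ has a uniformly bounded inverse when $\gamma\in K$, $\lambda=0$, $\tau=\bar\tau$ and $\eta$ is small.

Its index is zero. Indeed, $w\mapsto\cG_1$ is a scalar elliptic operator on a closed manifold. There are $3N(n+1)+\dim\V+2$ further unknowns, and as many conditions in \eqref{eq:gauge}, $\cG_2$ and $\cG_3$.

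So if the claim fails, there is a sequence with $\eta\to0$, $\gamma$ converging in $K$, $\|\xi\|=1$ and $D_\xi\cG(0)\xi\to0$. We pass to subsequences freely. By Lemmas \ref{lem:pos} and \ref{lem:flux}, the second component reads
\begin{equation}\label{eq:lin2}
\Big\|p_{j+1}-p_j+\frac1{N\ell}\big(R(u_j,\dot\gamma)\dot\gamma+\zeta^\perp(t_j)+\vartheta\be\big)\Big\|_*\to0 .
\end{equation}
In particular $\sup|p_{j+1}-p_j|\to0$. Apply Lemma \ref{lem:H} and Proposition \ref{prop:lin} to the first component, computing the variation of $a_j$ by Lemma \ref{lem:pos}. We get
\begin{equation}\label{eq:lin1}
\|w\|+\sup_j|c_j|+\sup_j\big|\bar T(u_j'/\ell+\sigma\be)-\mathsf T'(0)p_j\big|\to0 .
\end{equation}

Regard $u$ and $p$ as functions of $t=t_j$. Then $u$ is uniformly Lipschitz, and by \eqref{eq:lin2} so is $p$, up to a term tending uniformly to zero. Hence they converge uniformly to vector fields along the limit geodesic. We may assume that $\zeta,\vartheta,\sigma$ and $\kappa=\bar\tau T'(\bar\tau)/\bar T$ converge as well. By \eqref{eq:Jp}, the limits satisfy
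\[
\ell D_tp+R(u,\dot\gamma)\dot\gamma+\zeta^\perp+\vartheta\bt=0,\qquad D_tu^\perp=\ell p^\perp,\qquad \dot u^0=\ell(\kappa p^0-\sigma).
\]
The third component gives $\zeta=-\mu\Pi u^\perp$ and $\int u^0=\int p^0=0$.

The tangential equations and periodicity give, in turn, $\vartheta=0$, $p^0=0$, $\sigma=0$ and $u^0=0$. The normal equations give
\[
D_t^2u^\perp+R(u^\perp,\dot\gamma)\dot\gamma-\mu(\Pi u^\perp)^\perp=0 .
\]
So $u^\perp=0$ by \eqref{eq:coer}, and then $p^\perp=0$ and $\zeta=0$. Now \eqref{eq:lin1} gives $\sup|u'_j|\to0$. Thus $\|\xi\|\to0$, a contradiction.

\textbf{Step 3. The contraction.} By tameness, the bound on the inverse persists for $(\gamma,\lambda,\log(\tau/\bar\tau),\xi)$ in a neighborhood of fixed size of $K\times\{0\}$. The map $\xi\mapsto\xi-D_\xi\cG(0)^{-1}\cG(\xi)$ is then a contraction of a small fixed ball. Its fixed point satisfies $\|\xi\|\le C\|\cG(0)\|$.

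Any derivative of $\cG$ in the parameters alone is $O(\eta)$ at $0$, and hence at the fixed point. Differentiating $\cG=0$ repeatedly gives $\xi=\bO(\eta)$. The last assertion follows from uniqueness.
\end{proof}

At a solution $H-n=\beta\,\nu\cdot c_j$. So $m_j$ is the product of $c_j$ with a tame matrix close to $\int\beta\,\nu\otimes\nu$. Therefore
\begin{equation}\label{eq:c}
c_j=\bO(\tau/N)\cdot(\hat\lambda,\vartheta),
\end{equation}
and $\Sigma$ is CMC as soon as $\hat\lambda=0$ and $\vartheta=0$.

\subsection{The energy of the hypersurface}

Let ${\rm Area}$ be the $g$-area of $\Sigma$, and ${\rm Vol}$ the sum of the $g$-volumes of the $\Omega_j$. These, and $\ep$, are now functions of $(\gamma,\lambda,\tau)$. Consider the $1$-form
\[
\varpi=\ep^{1-n}\Big(d\,{\rm Area}-\frac n\ep\,d\,{\rm Vol}\Big).
\]
Vary the parameters, and let $\delta\gamma$ be the variation of $\gamma$. By \eqref{eq:xi}, on the support of $\beta$ the $j$th cell moves with velocity $\ep^{-1}Z_{j,a}+\bO(\eta)$, measured in $g$, where $a=\delta\gamma(t_j)$. The first variation formula, \eqref{eq:c} and $\cG_2=0$ give
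\begin{equation}\label{eq:varpi}
\varpi=\sum_jm_j\cdot\delta\gamma(t_j)+\bO(\tau\eta)\cdot(\hat\lambda,\vartheta)=\frac{\omega\tau}\ell\,(\hat\lambda,\vartheta)\cdot\big(\Theta(\delta\gamma,0)+\bO(\eta)\big).
\end{equation}
Since $\ell\,d\ell=dE=(\lambda,0)\cdot\Theta(\delta\gamma,0)$, we get in particular
\begin{equation}\label{eq:varpi2}
\varpi=\omega\tau\big(d\ell+\bO(\eta)\big).
\end{equation}

The form $\varpi$ need not be closed, because $\ep$ varies. We use the free parameter $\tau$ to make it exact.

\begin{lem}\label{lem:slice}
In either case of Theorem \ref{thm:rig}, after shrinking $\cM$, we can choose $\tau$ as a tame $\Z/N$-invariant function on $\cM$ such that
\[
\hat\ell=\ell+\bO(\eta),\qquad d\hat\ell=(1+\bO(\eta))\frac\varpi{\omega\tau}
\]
for a function $\hat\ell$ of $({\rm Area},{\rm Vol},\ep)$ alone. In case {\rm(A)}, $\tau=\bar\tau(1+\bO(\eta))$. In case {\rm(B)}, $\ep=\ell_0/(N\bar T)$.
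\end{lem}

\begin{proof}
Put $\mathsf A=\ep^{-n}{\rm Area}$, $\mathsf V=\ep^{-n-1}{\rm Vol}$, and
\[
S=n\ep\big(\mathsf A-(n+1)\mathsf V\big),\qquad \mathcal I=\frac1N\big((n-1)\mathsf A-n^2\mathsf V\big).
\]
Direct differentiation gives
\begin{equation}\label{eq:contact}
\varpi=dS-N\ep\,d\mathcal I .
\end{equation}

(A) Apply \eqref{eq:div} to the dilation field $Z_j=Y$ of the chart $\Phi_j$. We have $\dv_\Sigma Z_j=n+\bO(\ep^2)$ and $\dv Z_j=n+1+\bO(\ep^2)$. In the next chart $Z_j=Z_{j+1}+O_j^{-1}v_j+\bO(\ep^2)$, so
\[
\Fl_{j+1}(Z_j)=\Fl_{j+1}(Z_{j+1})+\omega\tau T(\tau)(1+\bO(\eta)).
\]
The left side of \eqref{eq:div} is $\bO(\tau/N)$ by \eqref{eq:c}, and $\ep^2=\bO(\tau\eta)$. When we sum over $j$ the terms $\Fl_j(Z_j)$ cancel, and we obtain
\[
S=\omega\tau\ell\,(1+\bO(\eta)).
\]
With \eqref{eq:varpi2} and \eqref{eq:contact} this gives $d\mathcal I=\omega T(\tau)\,d\tau+\bO(\tau\eta)$. So over each of the finitely many components of $\cM$,
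\[
\mathcal I={\rm const}+\omega\int_{\bar\tau}^\tau T+\bO(\bar\tau\eta).
\]
A suitable level set of $\mathcal I$ is therefore a graph $\tau=\bar\tau(1+\bO(\eta))$. It is $\Z/N$-invariant because $\mathcal I$ is. On it $\varpi=dS$, and we take $\hat\ell=S/(\omega\bar\tau)$.

(B) The condition on $\ep$ reads $T(\tau)e^\sigma=\bar T\ell/\ell_0$. Since $T'(\bar\tau)\ne0$, for small $\cM$ it has a solution $\tau=\hat\tau(\ell)+\bO(\eta)$, where $T(\hat\tau(\ell))=\bar T\ell/\ell_0$ and $\hat\tau(\ell_0)=\bar\tau$. Now $\ep$ is constant and $\varpi=d(\ep(\mathsf A-n\mathsf V))$.

Let $W(\tau)$ be the area minus $n$ times the volume of one period of $D_\tau$. The first variation formula gives $W'=\omega\tau T'$. So $\mathcal W(\ell)=N\ep W(\hat\tau(\ell))$ has $\mathcal W'=\omega\hat\tau>0$. Each cell is $\bO(\eta)$-close to a period, hence $\ep(\mathsf A-n\mathsf V)=\mathcal W(\ell)+\bO(\eta)$. We take $\hat\ell=\mathcal W^{-1}(\ep(\mathsf A-n\mathsf V))$.
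\end{proof}

Define the $\Z/N$-invariant function
\[
\mathcal F=\frac12\hat\ell^2+\frac{|\hat\lambda|^2}{2\mu}\qquad\text{on }\cM .
\]
By \eqref{eq:xi}, \eqref{eq:varpi} and Lemma \ref{lem:slice},
\begin{equation}\label{eq:F}
\mathcal F=\mathcal E+\bO(\eta),\qquad d\mathcal F=(\hat\lambda,\vartheta)\cdot\big(\Theta+\bO(\eta)\big).
\end{equation}

\begin{lem}\label{lem:crit}
For small $\eta$, a critical point of $\mathcal F$ gives a smooth CMC hypersurface of Delaunay type satisfying the estimates of Theorem \ref{thm:rig}. It bounds an immersed solid tube, and it is embedded if the geodesics of $K$ are simple.
\end{lem}

\begin{proof}
Since $\Theta$ is invertible on $T\cM$, \eqref{eq:F} gives $\hat\lambda=0$ and $\vartheta=0$. So $\Sigma$ is CMC, and it is smooth by elliptic regularity. As $\lambda=-\zeta$, \eqref{eq:xi} gives
\[
|\lambda|+\|\xi\|\le\frac C{N^2\bar\tau}.
\]
With Lemmas \ref{lem:pos} and \ref{lem:slice}, this implies all the estimates except the bound $C_0/N$ on the error.

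For that bound, $m_j=0$ and Lemma \ref{lem:flux} give $|b_j|\le C(N^{-1}+\|w\|^2)$. By Lemma \ref{lem:H}, the function $f$ which equals $L(w+\chi\mathcal J(a_j,b_j))$ on the $j$th cell satisfies
\[
\|f\|'\le CN^{-1}+C(\delta_1+\eta)\big(\|w\|+\sup(|a_j|+|b_j|)\big).
\]
If $\delta_1$ was chosen small, Proposition \ref{prop:lin} gives
\begin{equation}\label{eq:boot}
\|w\|+\sup(|a_j|+|b_j|)\le C/N .
\end{equation}

Two adjacent cells can meet only near their common neck. In the coordinates of that neck, $w$ changes the $x$-coordinate by $|w\psi_0|$. Young's inequality and $\rho\ge\tau_j\ge N^{-2}$ give
\[
|w|\le CN^{-1}r^{3/2}\le CN^{-1}\rho^{-1/4}(\rho+r^2)\le CN^{-1/2}(\rho+r^2).
\]
By \eqref{eq:neck} the sign of $x$ does not change. So the two cells lie on opposite sides of the neck hyperplane, and the $\Omega_j$ form an immersed solid tube.

If the geodesics of $K$ are simple and $\cM$ is small, compactness and the bounds on $u,u'$ give $\dist(q_j,q_k)\ge c|j-k|/N$ for $|j-k|\le N/2$. So cells can meet only if $|j-k|\le C$. Such cells lie in one chart, close to a straight unduloid, and nonadjacent ones are disjoint.
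\end{proof}

\subsection{The last step of the proof}

It remains to find critical points which give two distinct hypersurfaces. We use the following lemma, proved in Appendix \ref{app:B}.

\begin{lem}\label{lem:morse}
Let $\cB$ be a block with $0<k_0=\dim H(\cB)<\infty$. There is $\delta>0$, independent of $N$, such that every smooth $\Z/N$-invariant function $E'$ with $\|E'-E\|_{C^2(\cB)}\le\delta$ has a nonempty compact invariant set $\mathcal C\subset\cB$ of critical points with the following property. If $E'$ is constant on $\mathcal C$, then every invariant partition of $\mathcal C$ into finitely many nonempty closed sets has a $\Z/N$-orbit with at most $k_0$ members.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
Choose a block $\cB\subset U$ as in Definition \ref{def:ess}. Take it so close to $K$ that $\gamma\in\mathcal U$ whenever $(\gamma,\lambda)\in\cM$, $\gamma\in\cB$ and $\lambda$ is small. Apply Lemma \ref{lem:red} to $h=\mathcal F-\mathcal E=\bO(\eta)$, and Lemma \ref{lem:morse} to $E'=E_h$. By Lemma \ref{lem:crit}, each point of $\mathcal C$ gives a hypersurface as required. Suppose that these are all the same hypersurface $\Sigma$.

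Then they have the same area and size. They also have the same volume: the function $\sum_j1_{\Omega_j}$ is determined by its boundary $\Sigma$ up to a constant, and it vanishes on most of $M$. So $E'=\frac12\hat\ell^2$ is constant on $\mathcal C$.

Next, for a fixed sheet of $\Sigma$, the neck data $(q_j,e_j,\tau_j)$ are an isolated solution of the $2n+2$ equations \eqref{eq:gauge}. To see this, dilate the neck to radius one. Up to $O(\|w\|+\ep)$ and a sign, the derivative of these equations in the neck data consists of the Cauchy data of the Jacobi fields $\nu\cdot a+J_p/\rho$. At the neck we have
\[
\psi_1=1,\quad \psi_1'=0,\quad \psi_0=0,\quad \rho\psi_0'=n-1-n\rho,\quad \frac{d\log\rho}{d\log\tau}=\frac{1-\rho}{n-1-n\rho},
\]
and $J_{\be}$ is even in $x$. So by \eqref{eq:Jp} these Cauchy data determine $(a,p)$, with a uniform bound, and the derivative is invertible.

Since $\Sigma$ is compact, it follows that the tuple $(q_j)_{j\in\Z/N}$ is a locally constant function on $\mathcal C$. Its level sets form a finite invariant partition of $\mathcal C$. By Lemma \ref{lem:morse}, one of them is preserved by the rotation by $k/N$, for some $1\le k\le k_0$. This means $q_k=q_0$. But $\dist(q_0,q_k)=(1+o(1))k\ell/N$ as $\eta\to0$, a contradiction.
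\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and its corollaries]
We may assume $\delta<1$. For the second item apply (A) with $\tau^+=(1-\delta/2)\tau_*$, replacing $\bar\tau$ by $\min\{\bar\tau,\tau^+\}$.

For the first item, choose finitely many nontrivial compact intervals of regular parameters, so that the $\delta/2$-neighborhood of each point of $[0,\tau_*]$ contains one of them. If $J$ is such an interval, then $T(J)$ has nonempty interior. So for every small $\ep=n/H$ there is $N$ with $\ell_0/(N\ep)\in T(J)$, and (B) applies.

Corollary \ref{cor:all} now follows from Lemma \ref{lem:ess}. For Corollary \ref{cor:count}, take $\ep=2/H$ and let $J$ exhaust $(0,\frac14)$. There are $(\frac14-\frac1{2\pi}-o(1))\ell_0H$ admissible values of $N$, and each gives two surfaces. Different $N$ give distinct surfaces, because for parameters near $J$ and small error a surface determines the positions of its necks up to $o(\ep)$.
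\end{proof}

\section{Sharpness of the hypotheses}\label{sec:sharp}

\subsection{A closed geodesic without Delaunay type hypersurfaces}

We prove the first item of Theorem \ref{thm:sharp}. On a solid torus $\R/\Z\times\{|y|<\frac12\}$ in $M$ take
\[
g=\varphi(y)^2dx^2+|dy|^2,\qquad \varphi=1+\tfrac13y_1^3+y_1(y_2^2+\dots+y_n^2),
\]
and extend $g$ to $M$. Then $\partial_1\varphi=|y|^2$, and $\Gamma=\{y=0\}$ is a geodesic. Along any geodesic, $\varphi^2\dot x$ is constant and $\ddot y_1=\varphi|y|^2\dot x^2\ge0$. So the only closed geodesics in the solid torus are $\Gamma$ and its iterates.

Suppose that $\Sigma=\partial\Omega$ is a hypersurface as in the statement. For small $\delta$, each slice $\Sigma_x=\Sigma\cap\{x={\rm const}\}$ is transverse and $C^1$-close, on the scale $\ep$, to a round sphere of radius $\ep r$ and center $y_x$. Here $r$ is bounded below in terms of $\tau^-$. Let $\nu_0$ be the component of the unit normal along $\varphi^{-1}\partial_x$. The first variation formula for $\partial_{y_1}$, in the metric $g$, and the coarea formula give
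\begin{equation}\label{eq:obs}
0=\int_0^1\Big(\int_{\Sigma_x}|y|^2\sqrt{1-\nu_0^2}-\frac n\ep\int_{\Omega_x}|y|^2\,dy\Big)dx .
\end{equation}

Put $y=y_x+\ep z$. The bracket becomes $\ep^{n-1}\int|y_x+\ep z|^2d\mathfrak m(z)$ for a signed measure $\mathfrak m$. For a slice of an exact unduloid $D_\tau$, this measure has mass $\omega\tau$, first moment zero, and
\[
\int|z|^2d\mathfrak m=\omega\Big(\psi_1r^{n+1}-\frac n{n+2}r^{n+2}\Big)\ge\omega\tau r^2 .
\]
For small $\delta$ the actual moments are close to these. So the bracket is a positive definite quadratic form in $(y_x,\ep)$, times $\ep^{n-1}$. This contradicts \eqref{eq:obs}. \qed

\subsection{The threshold $\tau\sim N^{-2}$}

For $n=2$, the equation in the next lemma is the one found by Butscher \cite{Bu}.

\begin{lem}\label{lem:cat}
Consider CMC hypersurfaces of Delaunay type whose sizes and errors tend to zero, with $N\ep$ bounded above and below and $\max\tau_j\le C\ep^2$. Assign to the $j$th neck the time $s=2\ep j$. Along a subsequence, $q_j$ and $\ep^{-2}\tau_je_j$ converge uniformly to a Lipschitz loop $\mathsf q$ and a vector field $\mathsf p$ along it. They satisfy $\mathsf q'=\mathsf p/|\mathsf p|$ where $\mathsf p\ne0$, and
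\begin{equation}\label{eq:cat}
D_s\mathsf p=-c_n\nabla\Scal,\qquad c_n=\frac{|S^n|}{4(n+1)(n+3)|S^{n-1}|}.
\end{equation}
\end{lem}

\begin{proof}
The derivation of \eqref{eq:m} and \eqref{eq:B} does not use \eqref{eq:gauge}, and it applies to any hypersurface of Delaunay type. Hence
\[
P_j=\omega\tau_j(e_j+o(1)),\qquad O_jP_{j+1}-P_j=\ep^3B_j+O(\ep^4),\qquad v_j=2e_j+o(1).
\]
The rescaled cells converge to unit spheres. On a unit sphere, the right side of \eqref{eq:B} vanishes for any tensor that is affine in $Y$. So in computing the limit of $B_j$ we may move the center of the sphere to $Y=0$. Then both traces equal $-\frac13(\nabla_a{\rm Ric})(Y,Y)$, and
\[
B_j\cdot a=-\frac{|S^n|}{6(n+1)}\Big(1-\frac n{n+3}\Big)\nabla_a\Scal+o(1)=-2\omega c_n\nabla_a\Scal+o(1).
\]
Thus $(q_j,P_j/\omega\ep^2)$ is bounded and uniformly Lipschitz in $s$. The lemma follows from the Arzel\`a--Ascoli theorem.
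\end{proof}

If the second item of Theorem \ref{thm:sharp} failed, Lemma \ref{lem:cat} would apply to a subsequence. The limit would be $\Gamma$, with $\mathsf p$ tangent to $\Gamma$. By \eqref{eq:cat}, $\nabla\Scal$ would be tangent to $\Gamma$, contrary to the hypothesis.

For the third item, apply Theorem \ref{thm:rig}(A) to the orbit of $\Gamma$ with $\bar\tau=CN^{-2}$, where $C$ is large and fixed, and let $N\to\infty$. The hypersurfaces are embedded and their errors are $O(1/N)$, so Lemma \ref{lem:cat} applies. Here $\mathsf p$ has no zeros. The limit $\mathsf q$ is therefore smooth. It is $C^1$-close to $\Gamma$, hence simple. The tangential part of \eqref{eq:cat} gives $|\mathsf p|=c_n(c-\Scal)$ for a constant $c$. Then \eqref{eq:cat} is the Euler--Lagrange equation of $\int(c-\Scal)\,ds$. Since $\nabla\Scal$ is not everywhere tangent to $\mathsf q$, this curve is not a geodesic of $g$. \qed

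\appendix

\section{The proof of Lemma \ref{lem:del}}\label{app:A}

If the neck radius of $D$ is at least $\frac1{200}$, everything follows from compactness, with $\iota_\tau$ given by $x\mapsto xT(\tau)/\bar T$. So let $\rho\le\frac1{100}$.

On the neck region $\{r\le\frac12\}$ put $r=\rho\cosh^2s$. Then
\[
\psi_1=r+(1-\rho)\cosh^{2-2n}s,\qquad 1-\psi_1=k\tanh^2s,\qquad k=(1-\rho)\sum_{i=0}^{n-2}\cosh^{-2i}s-r ,
\]
and $\frac14\le k\le n$. Consequently
\[
\psi_0=\sqrt{(1+\psi_1)k}\,\tanh s,\qquad \frac{dl}{ds}=\frac{2r}{\sqrt{(1+\psi_1)k}},\qquad \frac{dx}{ds}=\psi_1\frac{dl}{ds}.
\]
All derivatives of $\psi_1$ and $k$ in $s$ and $\log\rho$ are bounded. So $(s,\theta)$ are uniform coordinates for the cylindrical metric. Since $|\int_0^sr^a\,ds|\le C_ar^a$, we get the first inequality in \eqref{eq:neck}. We also see that $x$, $r$ and all their derivatives in $s$ and $\log\rho$ are $O(r)$. Moreover $dx/ds\ge cr^2$ throughout, and $dx/ds\ge c\rho$ for $|s|\le1$. This gives the second inequality in \eqref{eq:neck}.

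The region $\{r\ge\frac18\}$ between two necks, translated by $-T/2$, depends smoothly on $\tau$ down to $\tau=0$, where it is a spherical zone. This is smooth dependence of the profile on its maximal radius. Both inequalities in \eqref{eq:neck} extend to $\{r\ge\frac12\}$ at once. Comparing the two descriptions at $r=\frac14$ shows that $T$ has bounded derivatives in $\log\rho$, and that $T\to2$ as $\rho\to0$. Note that $\log\rho$ has bounded derivatives in $\log\tau$.

Finally, let $\iota_\tau$ preserve $(s,\theta)$ on $\{r\le\frac14\}$ and $(x-T/2,\theta)$ on $\{r\ge\frac13\}$. In between, interpolate the two values of the profile parameter with a fixed cutoff. For small $\delta_0$ this is a diffeomorphism with the required bounds. \qed

\section{The proofs of Lemma \ref{lem:ess} and Lemma \ref{lem:morse}}\label{app:B}

We follow the ideas of Gromoll and Meyer \cite{GM} and of Marino and Prodi \cite{MaP}. The \emph{saturation} of a set is the union of the gradient lines in $E^{-1}[a,b]$ which meet it. We use two facts, valid for any smooth function satisfying the Palais--Smale condition.

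(i) Let $\cB_1,\dots,\cB_k\subset\cB$ be disjoint open saturated sets containing all critical points of $\cB$. Then $H(\cB)=\bigoplus_iH(\cB_i)$. Indeed, the lines which run from level $b$ to level $a$ form an open set $\cB_0$. Every other line accumulates at a critical point, so $\cB=\cB_0\cup\dots\cup\cB_k$. An open saturated subset of $\cB_0$ is a product with $[a,b]$ and has zero relative homology. Now apply the Mayer--Vietoris sequence.

(ii) A gradient line which crosses a region of width $d$ where the gradient has norm at least $c$ changes the value of the function by at least $cd$.

\begin{proof}[Proof of Lemma \ref{lem:ess}]
Approximation by broken geodesics and Sard's theorem show that the regular values of $E$ are open and dense, and that regular sublevels $E^b=\{E\le b\}$ have finite dimensional homology. Put $E_0=\ell_0^2/2$. In all three cases $K$ contains every nearby critical point of level $E_0$. By (ii), if $a<E_0<b$ are regular and close to $E_0$, the saturation of a small invariant neighborhood of $K$ is a block lying in any prescribed neighborhood.

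In the first case, the homology of this block is the local homology of $K$, which is finite dimensional \cite{GM}. For a Morse--Bott manifold it is $H_*(K;\Z/2)$, shifted by the index \cite{Bo}.

In the second case, work in the space of noncontractible loops. There $E^a$ is empty, and $H(\cB)=H_*(E^b)\ne0$ by (i). A loop with a self-intersection splits into two shorter loops, and if it is noncontractible then so is one of them. So the geodesics of $K$ are simple.

In the third case, let $\pi_k(M)$, $k\ge2$, be the first nonzero homotopy group. The Hurewicz theorem gives $H_{k-1}(\Lambda M)\cong\pi_k(M)$, while $H_{k-1}(M)=0$. For small $a>0$ the set $E^a$ retracts onto $M$. So over some field $H_*(E^b,E^a)\ne0$ for a large regular value $b$. Bisect $[a,b]$ repeatedly at regular values near the midpoint, using the exact sequence of a triple to keep the homology nonzero. The intervals shrink to a critical value $E_0$. For these intervals (i) gives $H(\cB)=H_*(E^b,E^a)\ne0$.
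\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:morse}]
The critical set $\mathcal C_0$ of $E$ in $\cB$ is compact. Let $\kappa$ be a cutoff function of $\|\nabla E\|^2$ on $\cB$. Choose it equal to $1$ near $\mathcal C_0$ and supported in a small neighborhood of $\mathcal C_0$, at positive distance from the complement of $\cB\cap E^{-1}(a,b)$. Put $\hat E=E+\kappa(E'-E)$.

For small $\delta$, the gradient of $\hat E$ is bounded below on $\overline\cB$ outside a small neighborhood of $\mathcal C_0$ on which $\kappa=1$. That neighborhood is covered by finitely many closed balls on which $\nabla\hat E$ is a linear Fredholm map plus a map with small Lipschitz constant, and hence is proper. So $\hat E$ satisfies the Palais--Smale condition on $\overline\cB$. Its critical set $\mathcal C$ there is compact and invariant, and consists of critical points of $E'$. The set $\cB$ is saturated for $\hat E$ too, with the same top and bottom. By (i), $\mathcal C$ is nonempty.

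Suppose that $E'$ is constant on $\mathcal C$, and let $\{\mathcal C_i\}$ be an invariant partition as in the statement. By (ii), the saturations $\cB_i$ of the $d$-neighborhoods of the $\mathcal C_i$ are disjoint for small $d$. The group $\Z/N$ permutes them, and $\sum_i\dim H(\cB_i)=k_0$ by (i). So any $\cB_i$ with nonzero homology has an orbit with at most $k_0$ members.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} R. G. Bettiol and P. Piccione, Delaunay-type hypersurfaces in cohomogeneity one manifolds, Int. Math. Res. Not. (2016); arXiv:1306.6043.
\bibitem{Bo} R. Bott, Nondegenerate critical manifolds, Ann. of Math. 60 (1954), 248--261.
\bibitem{Bu} A. Butscher, CMC surfaces in Riemannian manifolds condensing to a compact network of curves, arXiv:0910.4442.
\bibitem{BM} A. Butscher and R. Mazzeo, CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 653--706.
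\bibitem{De} C. Delaunay, Sur la surface de r\'evolution dont la courbure moyenne est constante, J. Math. Pures Appl. 6 (1841).
\bibitem{GM} D. Gromoll and W. Meyer, Periodic geodesics on compact Riemannian manifolds, J. Differential Geom. 3 (1969), 493--510.
\bibitem{HY} W.-Y. Hsiang and W.-C. Yu, A generalization of a theorem of Delaunay, J. Differential Geom. 16 (1981), 161--177.
\bibitem{Ka} N. Kapouleas, Complete constant mean curvature surfaces in Euclidean three-space, Ann. of Math. 131 (1990), 239--330.
\bibitem{Kl} W. Klingenberg, \emph{Lectures on Closed Geodesics}, Grundlehren 230, Springer, 1978.
\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, The structure of complete embedded surfaces with constant mean curvature, J. Differential Geom. 30 (1989), 465--503.
\bibitem{Ma} S. Ma, Constant mean curvature surfaces of Delaunay type along a closed geodesic, arXiv:1412.4240.
\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing on a submanifold, Geom. Funct. Anal. 16 (2006), 924--958.
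\bibitem{MaP} A. Marino and G. Prodi, Metodi perturbativi nella teoria di Morse, Boll. Un. Mat. Ital. (4) 11 (1975), suppl., 1--32.
\bibitem{MP1} R. Mazzeo and F. Pacard, Constant mean curvature surfaces with Delaunay ends, Comm. Anal. Geom. 9 (2001), 169--237.
\bibitem{MP2} R. Mazzeo and F. Pacard, Foliations by constant mean curvature tubes, Comm. Anal. Geom. 13 (2005), 633--670.
\bibitem{PX} F. Pacard and X. Xu, Constant mean curvature spheres in Riemannian manifolds, Manuscripta Math. 128 (2009), 275--295.
\bibitem{Ra} H.-B. Rademacher, Simple closed geodesics in dimensions $\ge3$, arXiv:2208.03044.
\bibitem{Ye} R. Ye, Foliation by constant mean curvature spheres, Pacific J. Math. 147 (1991), 381--396.
\end{thebibliography}

\end{document}
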